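\documentclass{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\numberwithin{equation}{section}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Mat}{\operatorname{Mat}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\PHom}{\operatorname{PHom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\op}{\operatorname{op}}
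\newcommand{\E}{\operatorname{E}}
\newcommand{\e}{\operatorname{e}}
\newcommand{\es}{\hat{\operatorname{e}}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}

\begin{document}

\title{Multiples of General Presentations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a finite dimensional algebra with $n$ simple modules, we describe how the canonical decomposition of a general presentation changes when its weight $\delta$ is multiplied by an integer. Every multiple of a wild weight is wild, with the sharp bound $\e(a\delta,b\delta)\geq ab$, and Schofield's formula for multiples holds from an explicit multiple on. After rescaling, the distinct summands of a canonical decomposition are part of a basis of $\Z^n$. This leads to a proof of the conjecture of Cerulli Irelli, Labardini-Fragoso and Schr\"oer on component clusters. We also show that an algebra is $\E$-tame if and only if its $g$-vector fan is dense, if and only if its moduli spaces of stable representations have dimension at most one.
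\end{abstract}

\maketitle

\section{Introduction}

A general representation of an acyclic quiver splits into indecomposable summands whose dimension vectors depend only on its own dimension vector $\alpha$. This is the canonical decomposition of Kac \cite{K}. Schofield \cite{S} found how it scales: to pass from $\alpha$ to $m\alpha$, one repeats each real or isotropic summand $m$ times and multiplies each of the other summands by $m$. Moreover, the distinct summands are linearly independent \cite{DW}.

Derksen and Fei \cite{DF} extended the canonical decomposition to an arbitrary finite dimensional algebra $A$ with $n$ simple modules. Representations are replaced by projective presentations, dimension vectors by weights $\delta\in\Z^n$ (also called $g$-vectors), and generic extensions by an invariant $\e(\delta,\eta)$. Their theorem says that $\delta_1\oplus\cdots\oplus\delta_s$ is a canonical decomposition exactly when the $\delta_i$ are indecomposable and $\e(\delta_i,\delta_j)=0$ for $i\neq j$. It gives no information on the multiples of a {\em wild} weight, that is, one with $\e(\delta,\delta)>0$. They asked \cite[Question 4.7]{DF} whether the multiples of a wild indecomposable weight are wild, and even indecomposable. Asai and Iyama \cite[Example 5.9]{AI} showed that indecomposability can fail, so Schofield's formula does not carry over as it stands. As far as we know, the question on wildness has remained open. Haerizadeh and Yassemi raise it again in \cite{HY1}, where they show that the summands of all canonical decompositions are linearly independent if and only if $A$ satisfies a certain {\em non-decreasing condition}, and ask whether that condition can fail. In \cite{HY2} they prove that every weight has some multiple whose wild summands stay indecomposable under further scaling.

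We settle these questions for every $A$. Theorem \ref{T:wild} states that
\[\e(a\delta,b\delta)\geq ab\qquad\text{for every wild $\delta$ and all }a,b\geq1,\]
and this bound is attained. Theorem \ref{T:mult} states that the canonical decomposition of $m\delta$ always arises by Schofield's rule from an expression of $\delta$ as a sum of integer vectors, and that this expression is the same for all $m\geq\dim\PHom_A(\delta)$. Here $\PHom_A(\delta)$ is the space of presentations of weight $\delta$. No threshold depending on $\delta$ alone would do. In Theorem \ref{T:basis} we prove that the distinct summands of a canonical decomposition are positive multiples of distinct members of a basis of $\Z^n$. So there are at most $n$ of them, and by Theorem \ref{T:n} there are $n$ only if all are rigid. This yields the conjecture of Cerulli Irelli, Labardini-Fragoso and Schr\"oer \cite[Conjecture 6.3]{CLS} on component clusters, including the case of infinite dimensional algebras. For finite dimensional algebras, the bound $n$ and its equality case were obtained in \cite{HY1} under the non-decreasing condition.

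An algebra is {\em $\E$-tame} if it has no wild weight, and {\em $g$-tame} if the rays through rigid weights are dense in $\R^n$. Plamondon and Yurikusa \cite{PY} proved that algebras of tame representation type have both properties. The two notions are compared in \cite[Section 6]{AI}, and their equivalence has been established for special families of algebras; see \cite[Section 7]{MP1}. We prove in Theorem \ref{T:dense} that the wild weights are the integer points of an open cone, which is dense in the complement of the closure of the $g$-vector fan. Theorem \ref{T:tame} then shows that $\E$-tameness and $g$-tameness are equivalent for all algebras, and that they hold exactly when all moduli spaces of stable representations have dimension at most one. The corresponding statement one level down, that all weights are rigid exactly when these moduli spaces are finite, was proved recently by Mousavand and Paquette \cite{MP2}.

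The proofs have two main ingredients. First, a general presentation of weight $m\delta$ can be defined over a division algebra of degree $m$. This device comes from the theory of non-commutative rank. Our Propositions \ref{P:div} and \ref{P:stab} are two-variable versions of the regularity lemma of Ivanyos, Qiao and Subrahmanyam \cite{IQS1} and of the blow-up bounds in \cite{DM,IQS2}; see also \cite{KVV}. Second, a tame indecomposable weight is a primitive vector. We prove this by combining a monodromy argument with a generic form of the reduction algorithm of the Kiev school \cite{D,CB}.

After fixing notation, we study presentations over division algebras in Section \ref{S:div} and carry out the reduction in Section \ref{S:red}. Section \ref{S:mult} contains the two theorems on multiples. Section \ref{S:summands} deals with the summands and the fan that they span, and Section \ref{S:tame} with tame algebras. The application to component clusters is given in Section \ref{S:CLS}.

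\section*{Notation and Background}

Let $k$ be an algebraically closed field of any characteristic, and let $A$ be a finite dimensional basic $k$-algebra whose quiver has $n$ vertices. Modules are finite dimensional, and $\hom$ is the dimension of $\Hom$. For a nonnegative vector $\beta\in\Z^n$, let $P(\beta)$ be the projective module in which the $v$-th indecomposable projective has multiplicity $\beta(v)$. A {\em presentation} is a map $f:P_1\to P_0$ of projective modules, viewed as a complex with two terms. If $P_i=P(\beta_i)$, its {\em weight} is $\beta_0-\beta_1$. For $\delta\in\Z^n$ we put
\[\PHom_A(\delta)=\Hom_A\bigl(P([-\delta]_+),P([\delta]_+)\bigr),\]
where $[\delta]_+(v)=\max\{\delta(v),0\}$. Thus $\PHom_A(m\delta)=\Mat_m(\PHom_A(\delta))$. A {\em general presentation of weight $\delta$} is a general element of $\PHom_A(\delta)$. We write $\delta(M)$ for the scalar product of $\delta$ with the dimension vector of a module $M$.

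For presentations $f:P_1\to P_0$ and $g:P_1'\to P_0'$, let
\[\E(f,g)=\Hom_A(P_1,P_0')\big/\{\varphi_0f-g\varphi_1\mid\varphi_i\in\Hom_A(P_i,P_i')\}.\]
Put $C_f=\Coker f$ and $K_f=\Ker\nu f$, where $\nu$ is the Nakayama functor. For every module $M$ there is an exact sequence
\[0\to\Hom_A(C_f,M)\to\Hom_A(P_0,M)\xrightarrow{f_M}\Hom_A(P_1,M)\to\Hom_A(M,K_f)^*\to0.\]
If $f$ has weight $\delta$ and $M=C_g$ in the second formula below, then this sequence and \cite[Lemma 3.4]{DF} give
\begin{equation}\label{eq:AR}
\delta(M)=\hom_A(C_f,M)-\hom_A(M,K_f),\qquad \E(f,g)\cong\Coker f_M\cong\Hom_A(C_g,K_f)^*.
\end{equation}

The number $\e(\delta,\eta)$ is the least value of $\dim\E(f,g)$ over all presentations $f,g$ of weights $\delta,\eta$. It is attained on a dense open subset of $\PHom_A(\delta)\times\PHom_A(\eta)$. We call $\delta$ and $\eta$ {\em compatible} if $\e(\delta,\eta)=\e(\eta,\delta)=0$, and we call $\delta$ {\em indecomposable} if a general presentation of weight $\delta$ is indecomposable. The weights of the indecomposable summands of a general presentation of weight $\delta$ form the {\em canonical decomposition} $\delta=\delta_1\oplus\cdots\oplus\delta_s$. We use the following facts from \cite[Sections 3 and 4]{DF}; see \cite[Section 2]{AI} for arbitrary characteristic.

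\begin{enumerate}
\item[(E1)] The function $\e$ is subadditive in each argument, and $\e(\delta,\eta)=0$ if $\delta\geq0$ or $\eta\leq0$.
\item[(E2)] If $\delta$ and $\eta$ are compatible, then $\delta(v)\eta(v)\geq0$ for all $v$, and a general presentation of weight $\delta+\eta$ is a direct sum of general presentations of weights $\delta$ and $\eta$. So the canonical decomposition of $\delta+\eta$ is the union of those of $\delta$ and $\eta$. Also $\e(\delta+\eta,\zeta)=\e(\delta,\zeta)+\e(\eta,\zeta)$ for all $\zeta$, and likewise in the second argument.
\item[(E3)] $\delta_1\oplus\cdots\oplus\delta_s$ is the canonical decomposition of $\sum\delta_i$ if and only if the $\delta_i$ are indecomposable and $\delta_i,\delta_j$ are compatible for $i\neq j$.
\end{enumerate}

As in \cite{AI}, a weight $\delta$ is {\em tame} if $\e(\delta,\delta)=0$, {\em wild} otherwise, and {\em rigid} if $\E(f,f)=0$ for some $f\in\PHom_A(\delta)$. So rigid weights count as tame here. The real weights of \cite{DF} are the rigid indecomposable ones. By (E1)--(E3), a sum of pairwise compatible tame weights is tame, the summands of a tame weight are tame, and a wild weight occurs at most once in any canonical decomposition.

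\section{Presentations over Division Algebras}\label{S:div}

\begin{lemma}\label{L:D}
For all $a,b\geq1$ there are a field $F\supseteq k$ and central division $F$-algebras $D_1,D_2$ of degrees $a,b$ such that $D_1\otimes_FD_2$ is a division algebra.
\end{lemma}

\begin{proof}
Let $L=k(s_1,\dots,s_a,t_1,\dots,t_b)$. Let $\sigma$ and $\tau$ permute cyclically the $s_i$ and the $t_j$ respectively, and let $L_0$ be their common fixed field. The skew polynomial ring $L[x;\sigma][y;\tau]$ with $xy=yx$ is a domain. It is free of finite rank over the central subring $L_0[x^a,y^b]$. Extending scalars to $F=L_0(x^a,y^b)$ therefore gives a division algebra. Since $L=L^\tau\otimes_{L_0}L^\sigma$, this algebra is the tensor product of the cyclic $F$-algebra generated by $L^\tau$ and $x$ with the one generated by $L^\sigma$ and $y$.
\end{proof}

Let $\Omega$ be an algebraic closure of $F$, and let $D$ be a central division $F$-algebra of degree $m$. Fix an isomorphism $D\otimes_F\Omega\cong\Mat_m(\Omega)$. Then $\PHom_A(\delta)\otimes_kD$ is an $F$-form of the space of presentations of weight $m\delta$ over $A_\Omega=A\otimes_k\Omega$. As $F$ is infinite, it is Zariski dense in that space. The values of $\e$ and the canonical decompositions are the same for $A$ and $A_\Omega$, because they are determined by the density of constructible sets defined over $k$. So we may compute them with presentations in $\PHom_A(\delta)\otimes_kD$.

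\begin{proposition}\label{P:div}
For all $\delta,\eta\in\Z^n$ and $a,b\geq1$, the number $\e(a\delta,b\eta)$ is divisible by $ab$.
\end{proposition}

\begin{proof}
Take $D_1,D_2$ as in Lemma \ref{L:D}. Choose $f\in\PHom_A(\delta)\otimes D_1^{\op}$ and $g\in\PHom_A(\eta)\otimes D_2$ with $\dim_\Omega\E(f,g)=\e(a\delta,b\eta)$. Let $W=\Mat_{b\times a}(\Omega)$. The map $(\varphi_0,\varphi_1)\mapsto\varphi_0f-g\varphi_1$ has the form $W^r\to W^s$. Each entry of its matrix is the sum of a right multiplication by an element of $D_1^{\op}$ and a left multiplication by an element of $D_2$. So the entries lie in the division algebra $D_1\otimes_FD_2$, which acts on $W$. Row and column operations over this algebra turn the matrix into an identity block bordered by zeros. Hence the cokernel $\E(f,g)$ is a direct sum of copies of $W$.
\end{proof}

We set $h(\delta,\eta)=\hom_A(P([-\delta]_+),P([\eta]_+))$. Note that $\e(\delta,\eta)\leq h(\delta,\eta)$ and $h(\delta,\delta)=\dim\PHom_A(\delta)$.

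\begin{proposition}\label{P:stab}
As a function of positive integers $a$ and $b$, the integer $\varepsilon(a,b)=\e(a\delta,b\eta)/ab$ takes its minimum whenever $a,b\geq h(\delta,\eta)$.
\end{proposition}

\begin{proof}
Write $h=h(\delta,\eta)$. We first show that $\varepsilon(a-1,b)\leq\varepsilon(a,b)$ if $a>h$ and $a\geq2$. Let $f,g$ be general of weights $a\delta,b\eta$, and put $M=C_g$. Then $H=\hom_A(P([-\delta]_+),M)$ is at most $bh$. By \eqref{eq:AR}, the map $f_M$ is an $a\times a$ block matrix of rank $R=aH-ab\,\varepsilon(a,b)$.

Choose a basis among the rows of $f_M$. Some block row contains at most $R/a$ of its members, and we delete that block row. Then we do the same with the columns of the remaining matrix. The result has rank at least $R(1-1/a)^2$, and it equals $f'_M$ for a submatrix $f'\in\PHom_A((a-1)\delta)$ of $f$. Since $R\leq abh<a^2b$, we get
\begin{align*}
\dim\E(f',g)&\leq(a-1)H-R\Bigl(1-\frac1a\Bigr)^2=(a-1)\Bigl(b\,\varepsilon(a,b)+\frac R{a^2}\Bigr)\\
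&<(a-1)b\,\bigl(\varepsilon(a,b)+1\bigr).
\end{align*}
The claim follows because $\varepsilon$ takes integer values.

For $a\geq h$ and any $a'$, the claim and (E1) give $\varepsilon(a,b)\leq\varepsilon(aa',b)\leq\varepsilon(a',b)$. The duality $\Hom_A(-,A)$ exchanges the two arguments of $\E$ and preserves $h$, so the same holds in the variable $b$.
\end{proof}

\begin{definition}
We denote the minimum in Proposition \ref{P:stab} by $\es(\delta,\eta)$. It is a nonnegative integer, and it is the limit of $\e(m\delta,m\eta)/m^2$.
\end{definition}

\begin{corollary}\label{C:cont}
The function $\es$ extends to a continuous function on $\R^n\times\R^n$ that is positively homogeneous and subadditive in each argument.
\end{corollary}

\begin{proof}
Homogeneity and subadditivity hold on $\Z^n$, so $\es$ extends to $\Q^n\times\Q^n$. There is a constant $c$ with $\es(\delta,\eta)\leq c\,|\delta||\eta|$. Subadditivity then gives $|\es(\delta,\eta)-\es(\delta',\eta)|\leq c\,|\delta-\delta'||\eta|$, and similarly for $\eta$. So $\es$ is Lipschitz on bounded sets.
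\end{proof}

The division algebra also constrains the summands.

\begin{proposition}\label{P:iso}
If $\gamma$ occurs exactly $c$ times in the canonical decomposition of $m\delta$, then $c\gamma\in m\Z^n$.
\end{proposition}

\begin{proof}
Let $D$ have degree $m$. Choose $f\in\PHom_A(\delta)\otimes D$ that decomposes over $\Omega$ according to the canonical decomposition of $m\delta$. It defines a map
\[X:\ P([-\delta]_+)\otimes D\to P([\delta]_+)\otimes D\]
of projective modules over the finite dimensional $F$-algebra $B=A\otimes_kD^{\op}$. Under the Morita equivalence between $B\otimes_F\Omega$ and $A_\Omega$, the complex $X\otimes_F\Omega$ corresponds to $f$.

Write $X=\bigoplus X_j$ with $X_j$ indecomposable, and let $f=\bigoplus f_j$ be the corresponding decomposition over $\Omega$. If $P$ is an indecomposable projective $A$-module, then $\End_A(P)\otimes D^{\op}$ is local. Hence every projective $B$-module has the form $P(\beta)\otimes D$, and the weight of each $f_j$ lies in $m\Z^n$.

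The isomorphism classes of indecomposable summands of $X_j\otimes_F\Omega$ correspond to the simple modules of $\End(X_j)\otimes_F\Omega$. These correspond to the $F$-embeddings into $\Omega$ of the center of the division algebra $\End(X_j)/\rad\End(X_j)$, which $\Aut(\Omega/F)$ permutes transitively. Conjugate complexes have the same weight, since the primitive idempotents and the radical of $A$ are defined over $k$. So all indecomposable summands of $f_j$ have the same weight. It follows that $c\gamma$ is the sum of the weights of some of the $f_j$.
\end{proof}

\section{Reduction of a General Presentation}\label{S:red}

In this section we prove that a tame indecomposable weight is {\em primitive}, which means that its entries have no common divisor. This is asserted in \cite{DF} after Definition 4.6, as a consequence of (E3). However, (E3) does not exclude that a multiple of a wild weight is tame and indecomposable, and that is the case we have to rule out. For the induction we need a larger class of matrix problems, namely bimodule problems with a derivation \cite{CB}.

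\begin{definition}
A {\em problem} is a triple $(\Gamma,N,\partial)$, where $\Gamma$ is a nonzero finite dimensional $k$-algebra, $N$ is a finite dimensional $\Gamma$-bimodule, and $\partial:\Gamma\to N$ is a $k$-linear derivation. Its {\em objects of size $a$} are the elements of $\Mat_a(N)$. For objects $x,y$ of sizes $a,b$, we denote by $\Hom(x,y)$ and $\E(x,y)$ the kernel and cokernel of
\[d_{x,y}:\Mat_{b\times a}(\Gamma)\to\Mat_{b\times a}(N),\qquad\varphi\mapsto\varphi x-y\varphi-\partial\varphi,\]
where $\partial$ acts on each entry.
\end{definition}

The rule $d_{x,z}(\psi\varphi)=d_{y,z}(\psi)\varphi+\psi\,d_{x,y}(\varphi)$ shows that the objects form a category in which $\dim\E$ is invariant under isomorphisms. The isomorphism classes of size $a$ are the orbits of $\GL_a(\Gamma)$ for the action $g\cdot x=(gx-\partial g)g^{-1}$. The differential of the orbit map at the identity is $d_{x,x}$.

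For $x_0\in N$ we may replace $\partial$ by $\varphi\mapsto\partial\varphi-\varphi x_0+x_0\varphi$. This only translates all objects by the scalar matrix $x_0I$. We call it a {\em shift}.

\begin{lemma}\label{L:cases}
Let $N'$ be a maximal proper sub-bimodule of $N$. Put $S=N/N'$, and let $\bar\partial:\Gamma\to S$ be the induced derivation. After a shift, one of the following holds:
\begin{enumerate}
\item $\bar\partial$ is surjective;
\item $\bar\partial=0$ and $S\cong\End_k(U)$ for a simple $\Gamma$-module $U$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $S\cong\Hom_k(U,W)$ for simple $\Gamma$-modules $U$ and $W$. The radical of $\Gamma$ annihilates $S$ on both sides, so the restriction of $\bar\partial$ to the radical is a map of bimodules. If this map is nonzero, then (1) holds. Otherwise $\bar\partial$ factors through the semisimple algebra $\Gamma/\rad\Gamma$. It is then inner, and a shift makes it zero. If $U\cong W$, we are in case (2). If not, $\Gamma$ maps onto $\End_k(U)\times\End_k(W)$. Choose $s\in\Hom_k(U,W)$ injective or surjective. Then $\varphi\mapsto\varphi s-s\varphi$ maps $\Gamma$ onto $S$, and the shift by a lift of $s$ leads to case (1).
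\end{proof}

\begin{proposition}\label{P:red}
Suppose that a general object of size $m$ has a local endomorphism ring, and that $\E(x,y)=0$ for some objects $x,y$ of size $m$. Then $m=1$.
\end{proposition}

\begin{proof}
We use induction on $\dim N$. If $N=0$, the endomorphism ring is $\Mat_m(\Gamma)$, which is local only if $m=1$. If $N\neq0$, we apply Lemma \ref{L:cases}.

{\em Case} (1). The kernel $\Gamma'$ of $\bar\partial$ is a subalgebra of $\Gamma$, and $(\Gamma',N',\partial)$ is a problem. Let $x,y\in\Mat_m(N')$. The map $\Mat_m(\Gamma/\Gamma')\to\Mat_m(S)$ induced by $d_{x,y}$ is $-\bar\partial$, which is bijective. By the snake lemma, $\Hom(x,y)$ and $\E(x,y)$ are the same in the two problems. For the same reason, the map
\[\GL_m(\Gamma)\times\Mat_m(N')\to\Mat_m(N),\qquad(g,x)\mapsto g\cdot x,\]
has surjective differential at $(1,x)$, so it is dominant. Hence every nonempty $\GL_m(\Gamma)$-stable open subset of $\Mat_m(N)$ meets $\Mat_m(N')$, and the same is true for pairs of objects. So the new problem satisfies both hypotheses, and $m=1$ by induction.

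{\em Case} (2). An object $z$ of size $a$ induces a linear operator $\bar z$ on $U^a$, and every endomorphism of $z$ acts on $U^a$ by an operator commuting with $\bar z$. Let $Z$ be the variety of triples $(z,\lambda,\mu)$, where $z$ has size $2m$, the operator $\bar z$ has no repeated eigenvalue, and $\lambda\neq\mu$ are two of its eigenvalues. An operator with an ordering of its distinct eigenvalues is a conjugate of a diagonal matrix, and $z\mapsto\bar z$ is a linear surjection. Hence $Z$ is irreducible. Its projection to $\Mat_{2m}(N)$ is dominant with finite fibres.

Call $(z,\lambda,\mu)$ {\em separated} if some endomorphism of $z$ acts by different scalars on the eigenlines of $\lambda$ and $\mu$. The separated triples form a constructible subset of $Z$. So this subset or its complement lies in a proper closed subset, whose projection is not dense. We conclude that
\begin{equation}\label{eq:all}
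\text{for general $z$, either all pairs $(\lambda,\mu)$ are separated or none is.}
\end{equation}

For a general pair $x,y$ of size $m$ we have $\E(x,y)=\E(y,x)=0$. So the map $(g,x,y)\mapsto g\cdot(x\oplus y)$ has surjective differential at $(1,x,y)$, and it is dominant. Thus a general $z$ is isomorphic to $x\oplus y$ with $\End(x)$ local. The projection onto $x$ separates an eigenvalue of $\bar x$ from an eigenvalue of $\bar y$. On the other hand, the $x$-block of an endomorphism of $x\oplus y$ lies in $\End(x)$, so it is a scalar plus a nilpotent element. Hence two eigenvalues of $\bar x$ are never separated. By \eqref{eq:all}, the operator $\bar x$ has only one eigenvalue. Its eigenvalues are distinct, so $m\dim U=1$.
\end{proof}

\begin{theorem}\label{T:prim}
Every tame indecomposable weight is primitive.
\end{theorem}

\begin{proof}
Let $m\eta$ be tame and indecomposable, with $\eta\in\Z^n$ and $m\geq1$. Put $P_1=P([-\eta]_+)$ and $P_0=P([\eta]_+)$. Consider the problem with $\Gamma=\End_A(P_0)\times\End_A(P_1)$, $N=\Hom_A(P_1,P_0)$ and $\partial=0$, where the first factor of $\Gamma$ acts on the left and the second on the right. Its objects of size $m$ are the elements of $\PHom_A(m\eta)$, its morphisms are the maps of complexes, and $\E$ has its usual meaning. Proposition \ref{P:red} gives $m=1$.
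\end{proof}

\section{Canonical Decomposition of Multiples}\label{S:mult}

\begin{theorem}\label{T:wild}
If $\delta$ is wild, then $\e(a\delta,b\delta)\geq ab$ for all $a,b\geq1$. In particular, every positive multiple of a wild weight is wild.
\end{theorem}

\begin{proof}
By Proposition \ref{P:div}, it suffices to show that $\delta$ is tame if $\e(a\delta,b\delta)=0$. In that case $m\delta$ is tame for $m=ab$, by (E1). Let $\delta_1,\dots,\delta_r$ be the distinct summands in its canonical decomposition, with multiplicities $c_1,\dots,c_r$. Each $\delta_i$ is tame, hence primitive by Theorem \ref{T:prim}. Proposition \ref{P:iso} now shows that $m$ divides $c_i$. So $\delta=\sum(c_i/m)\delta_i$ is a sum of pairwise compatible tame weights.
\end{proof}

The space $\E(f,f)$ is the normal space to the orbit of $f$. So the number of parameters of a general presentation of weight $m\delta$ is at least $m^2$ when $\delta$ is wild, while it is linear in $m$ when $\delta$ is tame.

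\begin{corollary}\label{C:open}
The set $\mc W=\{\theta\in\R^n\mid\es(\theta,\theta)>0\}$ is an open cone, and its integer points are exactly the wild weights.
\end{corollary}

\begin{proof}
Combine Theorem \ref{T:wild} with Corollary \ref{C:cont}.
\end{proof}

\begin{definition}
Let $\gamma^{[m]}$ stand for $\gamma\oplus\cdots\oplus\gamma$ ($m$ terms) if $\gamma$ is tame, and for the single term $m\gamma$ if $\gamma$ is wild. An {\em $m$-decomposition} of $\delta$ is an expression $\delta=\gamma_1+\cdots+\gamma_t$ with nonzero $\gamma_i\in\Z^n$ such that
\[m\delta=\gamma_1^{[m]}\oplus\cdots\oplus\gamma_t^{[m]}\]
is the canonical decomposition of $m\delta$.
\end{definition}

The $1$-decomposition is the canonical decomposition. Schofield's theorem says that for an acyclic quiver it is also an $m$-decomposition for every $m$.

\begin{theorem}\label{T:mult}
Let $\delta\in\Z^n$.
\begin{enumerate}
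\item For every $m\geq1$, the weight $\delta$ has an $m$-decomposition, and it is unique up to order.
\item The $m$-decomposition is the same for all positive integers $m\geq\dim\PHom_A(\delta)$, and it refines those for smaller $m$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Suppose that $\delta_i$ occurs $c_i>0$ times in the canonical decomposition of $m\delta$. If $\delta_i$ is tame, then $m$ divides $c_i$ by Theorem \ref{T:prim} and Proposition \ref{P:iso}, and we take $c_i/m$ terms equal to $\delta_i$. If $\delta_i$ is wild, then $c_i=1$, so $\delta_i/m\in\Z^n$ by Proposition \ref{P:iso}. This vector is wild, and we take it as a term. By Theorem \ref{T:wild}, the wild summands of $m\delta$ are exactly those that come from wild terms. This gives uniqueness.

(2) Let $\delta=\gamma_1+\cdots+\gamma_t$ be the $m$-decomposition for an arbitrary $m$, and let $m'\geq h(\delta,\delta)$. For $i\neq j$ the weights $m\gamma_i$ and $m\gamma_j$ are compatible, so $\es(\gamma_i,\gamma_j)=0$. By the sign condition in (E2), we have $[\pm\gamma_i]_+\leq[\pm\delta]_+$, and therefore $h(\gamma_i,\gamma_j)\leq h(\delta,\delta)$. Proposition \ref{P:stab} shows that $m'\gamma_i$ and $m'\gamma_j$ are compatible. By (E2), the $m'$-decomposition of $\delta$ is obtained by replacing each $\gamma_i$ with its own $m'$-decomposition. So it refines the $m$-decomposition. If also $m\geq h(\delta,\delta)$, then the two refine each other. They then have the same number of terms, and so they coincide.
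\end{proof}

The next example shows that Theorem \ref{T:wild} is sharp, and that the threshold in Theorem \ref{T:mult} has to depend on the algebra. It is modelled on \cite[Example 5.9]{AI}.

\begin{example}\label{Ex:pencil}
Fix $r\times r$ matrices $L_1,L_2,L_3$. Let $A$ have indecomposable projectives $P_x,P_y,P_z$ with endomorphism rings $k$ and
\[\Hom_A(P_y,P_x)=k^3,\qquad\Hom_A(P_x,P_z)=\Hom_A(P_y,P_z)=k^r.\]
There are no other maps, and composition with the three basis vectors of $k^3$ is given by the $L_i$. Let $\eta=(1,-1,0)$ and $\rho=(0,0,1)$. Then $\e(\eta,\eta)=1$, so $\e(a\eta,b\eta)=ab$ by (E1) and Theorem \ref{T:wild}.

A presentation of weight $m\eta$ is a triple of $m\times m$ matrices $X_i$, and a general one is indecomposable. We have $\e(\rho,m\eta)=0$, while $\e(m\eta,\rho)$ is the corank of $\sum L_i\otimes X_i$ for general $X_i$. So $\eta+\rho$ is the $m$-decomposition of $\delta=(1,-1,1)$ if and only if this matrix is invertible.

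Given $m_0$, choose a nonzero non-commutative polynomial $p(X_1,X_2)$ that vanishes on all matrices of size at most $m_0$. For large $m$ it does not vanish on $\Mat_m(k)$. It then takes a nonzero value in a division algebra of degree $m$, so its general value is invertible. Repeatedly replacing a matrix entry $a+bc$ by the block $\left(\begin{smallmatrix}a&b\\-c&1\end{smallmatrix}\right)$ (Higman's linearization), we find $L_i$ such that $L_1\otimes X_1+L_2\otimes X_2+L_3\otimes I$ is invertible exactly when $p(X_1,X_2)$ is. For this algebra, $\eta+\rho$ is the $m$-decomposition of $\delta$ for all large $m$, but for no $m\leq m_0$.
\end{example}

\begin{question}
We do not claim that the bound $\dim\PHom_A(\delta)$ is the best possible. What is the order of growth of the optimal threshold?
\end{question}

\section{The Summands and Their Fan}\label{S:summands}

By (E3), the sets of weights in the next theorem are exactly the sets of summands of canonical decompositions.

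\begin{theorem}\label{T:basis}
Let $\delta_1,\dots,\delta_r$ be distinct, pairwise compatible, indecomposable weights. Then they are linearly independent, and the primitive vectors on their rays are part of a basis of $\Z^n$. In particular, $r\leq n$.
\end{theorem}

\begin{proof}
We claim that if $x_i\in\Q$ and $\xi=\sum x_i\delta_i\in\Z^n$, then $x_i\delta_i\in\Z^n$ for every $i$. Applied to all rational multiples of a linear relation, the claim gives linear independence. It also says that the primitive vectors generate a saturated sublattice of $\Z^n$, so it proves the theorem.

The claim depends only on the class $x=(x_i)\in(\Q/\Z)^r$. By primary decomposition, we may assume that $x$ has order $m>1$, a power of a prime $p$. We are also free to multiply $x$ by an integer prime to $p$. We use induction on the number of nonzero entries of $x$. Write $x_i=c_i/m$ with $0\leq c_i<m$, and let $I\neq\emptyset$ be the set of all $i$ with $p\nmid c_i$.

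Suppose that $\delta_i$ is wild for some $i\in I$. After multiplying $x$, we may assume that $c_i=1$. The weights $c_j\delta_j$ are pairwise compatible, so $\delta_i$ occurs in the canonical decomposition of $m\xi=\sum c_j\delta_j$. Being wild, it occurs exactly once. Proposition \ref{P:iso} gives $x_i\delta_i=\delta_i/m\in\Z^n$. We replace $x_i$ by $0$ and apply the induction hypothesis.

Suppose instead that $\delta_i$ is tame for all $i\in I$. The weight
\[\sum_{i\in I}c_i\delta_i=m\xi-\sum_{i\notin I}c_i\delta_i\]
is divisible by $p$, and by (E3) its canonical decomposition contains $\delta_i$ exactly $c_i$ times for $i\in I$. So $c_i\delta_i\in p\Z^n$ by Proposition \ref{P:iso}. This contradicts Theorem \ref{T:prim}, because $p\nmid c_i$.
\end{proof}

\begin{lemma}\label{L:rigid}
Suppose that $\delta$ is compatible with each of $\eta_1,\dots,\eta_s$, and that the linear span of the $\eta_j$ contains a vector with all entries positive. Then $\delta$ is rigid.
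\end{lemma}

\begin{proof}
Choose $f$ of weight $\delta$ and $g_j$ of weight $\eta_j$ with $\E(f,g_j)=\E(g_j,f)=0$ for all $j$. Let $M$ be the image of a homomorphism $C_f\to K_f$. By \eqref{eq:AR},
\[\Hom_A(C_{g_j},M)\subseteq\Hom_A(C_{g_j},K_f)=0,\qquad\Hom_A(M,K_{g_j})\subseteq\Hom_A(C_f,K_{g_j})=0.\]
So $\eta_j(M)=0$ for all $j$, which forces $M=0$. Hence $\E(f,f)\cong\Hom_A(C_f,K_f)^*=0$.
\end{proof}

\begin{theorem}\label{T:n}
If $r=n$ in Theorem \ref{T:basis}, then every $\delta_i$ is rigid.
\end{theorem}

\begin{proof}
It suffices to treat $\delta_1$. Put $w=\es(\delta_1,\delta_1)$. For nonnegative rational numbers $x_i$, (E2) gives
\[\es\Bigl(\sum x_i\delta_i,\delta_1\Bigr)=\es\Bigl(\delta_1,\sum x_i\delta_i\Bigr)=x_1w.\]
The $\delta_i$ form a basis of $\Q^n$, so some standard basis vector $u$ has an expansion $u=\sum c_i\delta_i$ with $c_1\neq0$. Let $\xi=\sum\delta_i$. For small rational $t>0$, (E1) yields
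\[(1+tc_1)w=\es(\xi+tu,\delta_1)\leq w,\qquad(1-tc_1)w=\es(\delta_1,\xi-tu)\leq w.\]
Hence $w=0$, and $\delta_1$ is tame by Theorem \ref{T:wild}. So $\delta_1$ is compatible with all of $\delta_1,\dots,\delta_n$, and Lemma \ref{L:rigid} applies.
\end{proof}

For an acyclic quiver, every non-rigid summand can be counted twice in the bound $r\leq n$ \cite{DW}. No such improvement holds in general.

\begin{example}
Let $n\geq3$, and let $A$ have indecomposable projectives $T,T_1,\dots,T_{n-1}$ with endomorphism rings $k$. Let $\Hom_A(T_i,T)$ have basis $a_i,b_i$, let $\Hom_A(T_i,T_j)$ have basis $c_{ij}$ for $i\neq j$, and let $\Hom_A(T,T_i)=0$. We set $a_jc_{ij}=b_i$ and declare all other products of these basis maps to be zero. Let $\delta_i$ be the weight of $a_i:T_i\to T$. For $i\neq j$, the space $\E(a_i,a_j)$ is the quotient of $\Hom_A(T_i,T)$ by $a_i$ and $b_i$, so it vanishes. For $f,g\in\Hom_A(T_i,T)$, the space $\E(f,g)$ is the quotient by $f$ and $g$. So the $\delta_i$ are $n-1$ pairwise compatible tame indecomposable weights, and none of them is rigid.
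\end{example}

Call a primitive weight {\em persistent} if its $m$-decomposition has a single term for large $m$. Let $\Sigma(A)$ consist of the cones spanned by finite sets of persistent weights $\gamma_i$ with $\es(\gamma_i,\gamma_j)=0$ for $i\neq j$. It contains the $g$-vector fan, whose cones are spanned by pairwise compatible rigid indecomposable weights. That the summands of the multiples of a given weight span a simplicial cone was shown in \cite{HY2}.

\begin{corollary}
The set $\Sigma(A)$ is a fan, each of its cones is spanned by part of a basis of $\Z^n$, and its support contains $\Q^n$.
\end{corollary}

\begin{proof}
Let the $\gamma_i$ be as above, and let $\delta=\sum b_i\gamma_i$ with positive integers $b_i$. For large $m$, the canonical decomposition of $m\delta$ is $\bigoplus\gamma_i^{[mb_i]}$, by Proposition \ref{P:stab} and (E3). So the $\gamma_i$ are part of a basis by Theorem \ref{T:basis}, and they are determined by $\delta$. The relative interiors of two distinct cones therefore share no rational point, and so they are disjoint. As $\Sigma(A)$ is closed under taking faces, it is a fan.

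Now let $\delta\in\Z^n$ be arbitrary, and consider its $m$-decomposition for large $m$. The tame terms are persistent. Write a wild term as $b\gamma$ with $\gamma$ primitive. Then $mb\gamma$ is indecomposable for all large $m$, so $\gamma$ is persistent by Theorem \ref{T:mult}. Thus $\delta$ lies in a cone of $\Sigma(A)$.
\end{proof}

\section{Tame Algebras}\label{S:tame}

Let $\mc G\subseteq\R^n$ be the closure of the union of the rays through rigid weights, that is, the closure of the support of the $g$-vector fan. We compare it with the open cone $\mc W$ of Corollary \ref{C:open}. Given nonzero nonnegative vectors $u,v\in\Z^n$ with disjoint supports, we write $[a,b]=au-bv$.

\begin{lemma}\label{L:super}
Let $a,b$ be positive integers such that $[a,b]$ is tame. For rational numbers $0<a_1\leq a$ and $0<b_1\leq b$, we have
\[\es([a_1,b],[a,b_1])\geq\es([a_1,b],[a,b])+\es([a,b],[a,b_1]).\]
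\end{lemma}

\begin{proof}
After passing to multiples, it suffices to prove the inequality for $\e$ when $a_1$ and $b_1$ are integers. Put $P_1=P(bv)$ and $P_0=P(au)$, with direct summands $P_1'=P(b_1v)$ and $P_0'=P(a_1u)$. Let $(f,g)$ be a general pair in $H=\Hom_A(P_1,P_0)$. Let $f':P_1\to P_0'$ be the projection of $f$, and let $g':P_1'\to P_0$ be the restriction of $g$. Then $(f',g')$ is a general pair of weights $[a_1,b]$ and $[a,b_1]$. Consider the subspaces
\[L'=\Hom_A(P_0',P_0)f'\subseteq L=\End_A(P_0)f,\qquad R'=g'\Hom_A(P_1,P_1')\subseteq R=g\End_A(P_1)\]
of $H$. Since $[a,b]$ is tame, $L+R=H$. So the natural map
\[\E(f',g')=H/(L'+R')\ \longrightarrow\ H/(L'+R)\oplus H/(L+R')=\E(f',g)\oplus\E(f,g')\]
is surjective.
\end{proof}

\begin{proposition}\label{P:farey}
Let $U\subseteq\R^n$ be a nonempty open cone whose integer points are all tame. Then $U$ contains a rigid weight.
\end{proposition}

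\begin{proof}
Choose $\theta\in U\cap\Z^n$ with no zero entry. If all its entries have the same sign, then it is rigid. Otherwise let $u=[\theta]_+$ and $v=[-\theta]_+$. Call $p=[a,b]$ and $q=[a',b']$ a {\em Farey pair} if $a,b,a',b'$ are positive integers with $a'b-ab'=1$ and the segment from $p$ to $q$ lies in $U$. For large $j$, the weights $[j,j+1]$ and $[1,1]$ form such a pair. Choose a Farey pair $(p,q)$ for which the nonnegative integer $c=\es(p,q)$ is minimal. Since $(p,p+q)$ and $(p+q,q)$ are also Farey pairs, $\es(p,p+q)\geq c$ and $\es(p+q,q)\geq c$.

Put $\lambda=(b+b')/b$ and $\mu=(a+a')/a'$. Then $\lambda p=[a_1,b+b']$ with $a_1<a+a'$, and $\mu q=[a+a',b_1]$ with $b_1<b+b'$. Lemma \ref{L:super}, applied to the tame weight $p+q$, gives
\[\lambda\mu c\geq\lambda\,\es(p,p+q)+\mu\,\es(p+q,q)\geq(\lambda+\mu)c.\]
However,
\[\frac1\lambda+\frac1\mu=1+\frac{a'b-ab'}{(a+a')(b+b')}>1,\]
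so $c=0$. Furthermore $\mu q-\lambda p\geq0$, so (E1) gives $\es(\mu q,p)\leq\es(\lambda p,p)=0$. Thus for large $m$, the weight $mp$ is compatible with both $mp$ and $mq$. The span of $p$ and $q$ contains $u+v$, whose entries are all positive. By Lemma \ref{L:rigid}, the weight $mp\in U$ is rigid.
\end{proof}

\begin{theorem}\label{T:dense}
The cone $\mc W$ is a dense open subset of $\R^n\setminus\mc G$. In particular, every integer point of $\mc G$ is tame.
\end{theorem}

\begin{proof}
The continuous function $\es(\theta,\theta)$ vanishes on the rays through rigid weights, so $\mc W\cap\mc G=\emptyset$. If $\mc W$ were not dense in $\R^n\setminus\mc G$, then some nonempty open cone would miss both $\mc W$ and $\mc G$. This is impossible by Corollary \ref{C:open} and Proposition \ref{P:farey}.
\end{proof}

An individual tame weight need not lie in $\mc G$.

\begin{example}
Let $A$ have two indecomposable projectives with $\End_A(P_x)=k[s]/(s^2)$, $\End_A(P_y)=k[t]/(t^2)$ and $\Hom_A(P_x,P_y)=0$. Let $\Hom_A(P_y,P_x)$ have basis $a,sa,b,bt$, with $at=sb=0$. For $\lambda\neq0,1$ we have $\E(a+b,a+\lambda b)=0$, so $\delta=(1,-1)$ is tame. It is not rigid, because the automorphism group of $P_x\oplus P_y$ moves a presentation in at most three dimensions. The invariant $\e$ can only decrease on passing to a quotient algebra. Counting dimensions modulo $t$ and modulo $s$, we find that $\gamma=(i,-j)$ with $i,j>0$ satisfies
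\[\e(\gamma,\gamma)\geq\max\{3ij-2i^2-j^2,\ 3ij-i^2-2j^2\}.\]
This is positive if $1/2<i/j<2$ and $i\neq j$. So $\delta\notin\mc G$.
\end{example}

We now turn to stability in the sense of King \cite{Ki}. For $\theta\in\Z^n$, a module $M$ with $\theta(M)=0$ is {\em $\theta$-semistable} if $\theta(M')\geq0$ for all quotients $M'$. It is {\em $\theta$-stable} if it is nonzero and the inequality is strict for all proper nonzero quotients. The semistable modules of dimension vector $\alpha$ have a projective moduli space. The stable ones form an open subset $\mc M_\alpha^\theta$ of it. We need the following result of Asai--Iyama \cite[Theorem 1.4]{AI} and Fei \cite{F}.
\begin{enumerate}
\item[(E4)] If $\theta(M')\geq0$ for all quotients $M'$ of $M$, then $f_M$ is surjective for some $l\geq1$ and some $f\in\PHom_A(l\theta)$.
\end{enumerate}
The dimension count in the second part of the next proof is similar to one in \cite{MP2}.

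\begin{proposition}\label{P:moduli}
\begin{enumerate}
\item If $\theta$ is tame, then $\dim\mc M_\alpha^\theta\leq1$ for all $\alpha$.
\item If $A$ has a wild weight, then for every $m\geq1$ there are $\theta$ and $\alpha$ with $\dim\mc M_\alpha^\theta>m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Suppose that the closure $Y$ of a component of $\mc M_\alpha^\theta$ has dimension $d\geq2$. Let $Y'\subsetneq Y$ be the closed set of points that are not stable. By (E4) and quasi-compactness, there is a single $l$ such that for every semistable $M$ of dimension vector $\alpha$, the map $f_M$ is bijective for some $f\in\PHom_A(l\theta)$. The function $M\mapsto\det f_M$ is a semi-invariant of weight $l\theta$. So its zero set $Z_f\subseteq Y$ is the zero set of a section of an ample line bundle. By the choice of $l$, any given point of $Y$ lies outside $Z_f$ for general $f$.

Choose first $f$ and then $g$ general in $\PHom_A(l\theta)$. Then $\E(g,f)=0$. The set $Z_f\cap Z_g$ is nonempty of dimension at least $d-2$. Its intersection with $Y'$ has dimension at most $d-3$, and is empty if $d=2$. So there is a stable module $S$ for which neither $f_S$ nor $g_S$ is bijective. This means that $\Hom_A(C_f,S)\neq0$ and $\Hom_A(S,K_g)\neq0$. Let $S'$ be the image of a nonzero map $C_f\to S$. Then $\Hom_A(S',K_g)\subseteq\Hom_A(C_f,K_g)=0$, so $\theta(S')\geq0$ by \eqref{eq:AR}. Stability forces $S'=S$, which contradicts $\Hom_A(S,K_g)\neq0$.

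(2) Let $\delta$ be wild, and let $f:P_1\to P_0$ be any element of $H=\PHom_A(m\delta)$. Then $\delta$ is negative on some quotient of $C_f$. Indeed, otherwise (E4) would give $\e(l\delta,m\delta)=0$ for some $l$, contrary to Theorem \ref{T:wild}. Among the nonzero quotients $S$ of $C_f$ that minimize $\delta(S)/\dim S$, take one of least dimension. Then $\delta(S)\leq-1$, and $S$ is stable for
\[\theta=(\dim S)\,\delta-\delta(S)\,(1,\dots,1).\]
Only finitely many dimension vectors are possible for $S$, so one of them, say $\alpha$, occurs for a dense set of $f$. It determines $\theta$.

Let $X\subseteq\Rep_\alpha(A)$ be the set of $\theta$-stable points. Let $Z$ be the variety of triples $(f,\pi,S)$, where $f\in H$, $S\in X$, and $\pi:P_0\to S$ is an epimorphism with $\pi f=0$. For fixed $\pi$, the map $f\mapsto\pi f$ from $H$ to $\Hom_A(P_1,S)$ is surjective. So every fibre of $Z\to X$ has dimension at most
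\[\hom_A(P_0,S)+\dim H-\hom_A(P_1,S)=\dim H+m\delta(S)\leq\dim H-m.\]
The projection $Z\to H$ has dense image, and $\GL_\alpha$ acts freely on its fibres. So $\dim Z\geq\dim H+\dim\GL_\alpha$. Therefore
\[\dim\mc M_\alpha^\theta=\dim X-\dim\GL_\alpha+1\geq m+1.\qedhere\]
\end{proof}

\begin{theorem}\label{T:tame}
For a finite dimensional algebra $A$, the following are equivalent:
\begin{enumerate}
\item $A$ is $\E$-tame, that is, every weight is tame.
\item $A$ is $g$-tame, that is, $\mc G=\R^n$.
\item $\dim\mc M_\alpha^\theta\leq1$ for all $\theta$ and $\alpha$.
\item The dimensions of the spaces $\mc M_\alpha^\theta$ are bounded.
\end{enumerate}
\end{theorem}

\begin{proof}
An open cone is empty if and only if it has no integer point. So (1) says that $\mc W=\emptyset$, which is equivalent to (2) by Theorem \ref{T:dense}. Proposition \ref{P:moduli} gives $(1)\Rightarrow(3)$ and $(4)\Rightarrow(1)$, and $(3)\Rightarrow(4)$ is trivial.
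\end{proof}

An algebra of tame representation type satisfies (3), so we recover the theorem of Plamondon and Yurikusa \cite{PY}. Our argument does not reach bricks that are stable for no weight.

\begin{question}
Does every family of bricks over an $\E$-tame algebra depend on at most one parameter?
\end{question}

\section{Application to Component Clusters}\label{S:CLS}

We recall the setting of \cite{CLS}. Let $\Lambda$ be the quotient of the completed path algebra over $\mathbb C$ of a quiver with $n$ vertices by an ideal contained in the square of the arrow ideal $\mathfrak m$. It may be infinite dimensional. An invariant $E_\Lambda(\mc M,\mc N)$ is defined for finite dimensional decorated representations of $\Lambda$. An irreducible component of a variety of decorated representations is {\em strongly reduced} if the generic codimension of an orbit in it equals the generic value of $E_\Lambda(\mc M,\mc M)$. A {\em component cluster} is a maximal set of indecomposable strongly reduced components such that $E_\Lambda$ vanishes generically on $Z\times Z'$ for all distinct members $Z,Z'$. It is {\em $E$-rigid} if $E_\Lambda(\mc M,\mc M)$ vanishes generically on each member.

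Two known results connect this with presentations. First, let $\Lambda_p=\Lambda/\mathfrak m^p$. The varieties of decorated representations whose underlying modules have dimension less than $p$ are the same for $\Lambda$ and $\Lambda_p$, and so are the $E$-invariants between such representations \cite[Lemma 2.2 and Proposition 3.5]{CLS}. Second, put $A=\Lambda_p^{\op}$. Dualizing and taking minimal presentations identifies the decorated representations of $\Lambda_p$ with the presentations over $A$ up to homotopy, and $E_{\Lambda_p}$ with $\dim\E$, with the arguments exchanged. By Plamondon's theorem \cite[Theorem 1.2]{P}, the strongly reduced components then correspond bijectively to the weights, in such a way that general points correspond to general presentations.

\begin{corollary}[{\cite[Conjecture 6.3]{CLS}}]
Every component cluster of $\Lambda$ has at most $n$ elements. It has exactly $n$ elements if and only if it is $E$-rigid.
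\end{corollary}

\begin{proof}
For large $p$, any finite subset of a component cluster gives distinct, pairwise compatible, indecomposable weights of $A=\Lambda_p^{\op}$. So a component cluster has at most $n$ elements by Theorem \ref{T:basis}. If it has $n$ elements, then it is $E$-rigid by Theorem \ref{T:n}.

Conversely, take an $E$-rigid component cluster and a general point on each member. Let $d$ be the total dimension of the underlying modules, and choose $p>d^2+1$. The direct sum of these points corresponds to a presentation $f$ over $A$ with $\E(f,f)=0$ and $\dim C_f=d$. Let $f^-$ be the cone of the universal map from the stalk complex $A$ to $f^{\oplus d}$. By \cite[Section 5, Theorem 5.4]{DF}, the presentation $f\oplus f^-$ is rigid and has $n$ nonisomorphic indecomposable summands in the homotopy category. The cokernel of $f^-$ is a quotient of $C_f^{\oplus d}$, so all these summands have cokernels of dimension less than $p$. They therefore define $n$ indecomposable strongly reduced components for $\Lambda$ itself, between which $E_\Lambda$ vanishes generically. These include the members of the given cluster. By maximality, the cluster has $n$ elements.
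\end{proof}

\end{document}
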